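\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmI}{Theorem}
\renewcommand{\thethmI}{\Roman{thmI}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setting}[thm]{Setting}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\sL}{\mathcal L}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Spec}{Spec}
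\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The Bogomolov--Tschinkel Conjecture with One Branch Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bogomolov and Tschinkel conjectured that the finite \'etale covers of any curve of genus at least two over $\overline{\F}_p$ dominate all curves. We prove this, for every $p$, for curves having a tame automorphism of order at least four with a fixed point, whatever the genus of the quotient. For an arbitrary curve we prove it once a single prescribed tame branch point is allowed. We also prove the version of the conjecture for tame covers of affine hyperbolic curves.
\end{abstract}

\maketitle

\section{Introduction}

A curve maps onto very few other curves, but its \'etale covers can map onto many. Let $X,Y$ be smooth projective curves over $k=\overline{\F}_p$. One says that $X$ \emph{lies over} $Y$, and writes $X\Rightarrow Y$, if there is a diagram of curves
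\[
X\xleftarrow{\ \text{finite \'etale}\ }X'\xrightarrow{\ \text{nonconstant}\ }Y.
\]
The curve $X$ is \emph{universal} if it lies over every curve. Curves of genus $0$ or $1$ are not universal, since their \'etale covers have the same genus. In higher genus the first result is the following.

\begin{thm}[Bogomolov--Tschinkel {\cite[Thm.~1.7]{BT02}}]
For $p\geq5$, every hyperelliptic curve of genus at least $2$ over $\overline{\F}_p$ is universal.
\end{thm}

Bogomolov and Tschinkel conjectured that, for every $p$, all curves of genus at least $2$ over $\overline{\F}_p$ are universal \cite[Conj.~2.6]{BT02}. Poonen \cite{Poo05} showed, under additional hypotheses, that a Galois cover of a curve of genus at most $2$ lies over a hyperelliptic curve. Over $\overline{\mathbb Q}$, Buonerba \cite{Buo26} recently proved that every Galois cover of $\PP^1$ of genus at least $2$ is universal. All these arguments start from a quotient of small genus, which supplies a map to $\PP^1$ or to an elliptic curve with multiple fibers. In this note we allow quotients of any genus.

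\begin{thmI}[cf.~\S\ref{sec:main}]\label{main}
Let $p$ be any prime, let $k=\overline{\F}_p$, and let $e\geq4$ be an integer prime to $p$.
\begin{enumerate}[label={\rm(\arabic*)}]
\item A curve of genus at least $2$ over $k$ is universal if it has an automorphism of order $e$ with a fixed point.
\item Let $C$ be a curve of positive genus, let $P\in C(k)$, and let $Y$ be any curve. There is a cover $C'\to C$, \'etale outside $P$ and with all ramification indices in $\{1,e\}$, such that $C'$ dominates $Y$.
\item Let $U$ be an affine hyperbolic curve over $k$, and let $V$ be a nonempty open subset of any curve. There is a connected finite \'etale cover $U'\to U$, tame along the boundary, with a nonconstant morphism $U'\to V$.
\end{enumerate}
\end{thmI}

For example, (1) applies to every curve of genus $g\geq2$ with an automorphism of prime order $\ell\geq5$ such that $\ell\nmid p(g-1)$. Part (2) is the conjecture up to one branch point, and part (3) is its tame affine version. We do not prove the conjecture for all projective curves; Remark \ref{limits} explains where the method stops. Correspondences between affine curves in characteristic $p$ have also been studied by Tamagawa \cite{Tam03,Tam21}. We have not been able to consult the full text of these papers, and cannot exclude an overlap with part (3).

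The main step is to show that any curve $C$ with three marked points can be traded for the line with three marked points (Theorem \ref{unit equation} and Corollary \ref{genus reduction}). For this we construct a solution of the unit equation $u+v=1$ on a cover of $C$ that is \'etale everywhere, including over the marked points. The cover is pulled back from the Lang isogeny, so it parametrizes line bundles on $C$ which the partial Frobenius changes by one zero and one pole. The function $u$ is a ratio of two values of the associated shtuka function. Such line bundles, and the vanishing lemma that controls them, are due to Drinfeld \cite{Dri77}; see also Mumford \cite{Mum78}. Special values of the shtuka function and related units were studied by Thakur \cite{Tha93} and Anderson \cite{And94}. Once on the line, we combine the isogeny argument of \cite{BT02} with the tame Belyi theorem.

\bigskip
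\noindent\textbf{Notation and conventions}
\begin{enumerate}[label=(\arabic*)]
\item We put $k=\overline{\F}_p$. A \emph{curve} is smooth, projective and connected over $k$, and its \emph{points} are its $k$-points. An \emph{affine hyperbolic curve} is the complement of a nonempty finite set $\Sigma$ in a curve $C$ with $2g(C)-2+|\Sigma|>0$.
\item A \emph{cover} is a nonconstant $k$-morphism $h\colon Z\to Y$ of curves. Its ramification index at $z$ is $e_z(h)$. It is \emph{tame} if all $e_z(h)$ are prime to $p$; it is then separable.
\item We use freely that a curve of positive genus has \'etale covers of arbitrarily large degree.
\end{enumerate}

\section{Multiple fibers}

We need a version of the relation $\Rightarrow$ that remembers the multiplicities of fibers.

\begin{defn}
A \emph{weight} on a curve $Y$ is a function $m\colon Y(k)\to\Z_{\geq1}$ whose values are prime to $p$ and almost all equal to $1$. We write $X\Rightarrow(Y,m)$ if there are an \'etale cover $X'\to X$ and a cover $f\colon X'\to Y$ such that
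\[
m(f(x))\mid e_x(f)\qquad\text{for all }x\in X'(k).
\]
We write $(Y;m_1y_1,\dots,m_ry_r)$ for the curve $Y$ with weight $m_i$ at the distinct points $y_i$ and weight $1$ elsewhere. Finally, $T(a,b,c)$ denotes $\PP^1$ with weights $a,b,c$ at $0,\infty,1$, in this order.
\end{defn}

The following rules will be used throughout. The second is Abhyankar's lemma.

\begin{lem}\label{rules}
Suppose that $X\Rightarrow(Y,m)$.
\begin{enumerate}[label={\rm(\arabic*)}]
\item Let $h\colon Y\to Z$ be a cover, and let $n$ be a weight on $Z$ with $n(h(y))\mid m(y)e_y(h)$ for all $y$. Then $X\Rightarrow(Z,n)$.
\item Let $h\colon Z\to Y$ be a cover with $e_z(h)\mid m(h(z))$ for all $z$. Then $X\Rightarrow(Z,m')$, where $m'(z)=m(h(z))/e_z(h)$.
\item If $Y\Rightarrow(Z,n)$, then $X\Rightarrow(Z,n)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $f\colon X'\to Y$ be as in the definition. For (1), use $h\circ f$.

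For (2), let $X''$ be the curve whose function field is a compositum of $k(X')$ and $k(Z)$ over $k(Y)$. Let $w$ be a point of $X''$, with images $x\in X'$, $z\in Z$ and $y\in Y$. Let $t$ be a uniformizer at $y$, and put $d=e_z(h)$. Since $p\nmid d$, the completed local field at $z$ is $k((t^{1/d}))$. The order of $t$ at $x$ is divisible by $d$, so Hensel's lemma shows that $t$ is a $d$-th power in the completed local field at $x$. The completed local fields at $w$ and $x$ are therefore equal. Hence $X''\to X'$ is \'etale, and the index of $X''\to Z$ at $w$ is $e_x(f)/d$, which is a multiple of $m'(z)$.

For (3), choose an \'etale cover $Y'\to Y$ and a cover $Y'\to Z$ as in the definition of $Y\Rightarrow(Z,n)$. Apply (2) to the first map and then (1) to the second.
\end{proof}

In particular, taking $h=\mathrm{id}$ in (1), we may replace the values of a weight by divisors of them.

\section{A criterion for universality}

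We first recall the tame Belyi theorem \cite[Thm.~5.6]{Sai97}, \cite{SY20}, in a form with marked points.

\begin{lem}\label{Belyi}
Let $Y$ be a curve and let $\Sigma\subset Y(k)$ be finite. There is a tame cover $\beta\colon Y\to\PP^1$ which is \'etale outside $\{0,1,\infty\}$ and maps $\Sigma$ into $\{0,1,\infty\}$.
\end{lem}

\begin{proof}
Every curve over $k$ admits a tame cover $h\colon Y\to\PP^1$, by \cite[Prop.~8.1]{Ful69} for $p>2$ and by \cite{SY20} for $p=2$. Choose a power $q$ of $p$ such that $\PP^1(\F_q)$ contains $h(\Sigma)$ and the branch points of $h$. Then $\beta=h^{q-1}$ has the required properties.
\end{proof}

For $m=2$ and $p\geq5$, the next statement is \cite[Cor.~2.4]{BT02}. The use of an isogeny in the proof is taken from there.

\begin{prop}\label{elliptic criterion}
Suppose that $X\Rightarrow(E;mO)$, where $(E,O)$ is an elliptic curve and $m\geq2$ is prime to $p$. Then $X$ is universal.
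\end{prop}

\begin{proof}
Let $n\geq1$ be prime to $p$, and put $N=mn$. Choose a cover $h\colon E\to\PP^1$. Choose a model of $(E,O)$ over a finite field $\F_q$ so large that $h^{-1}(\mu_N)\subset E(\F_q)$. The Lang isogeny $E\to E$, that is, the $q$-Frobenius minus the identity, is \'etale with kernel $E(\F_q)$. By Lemma \ref{rules}\,(2), $X$ lies over $E$ with weight $m$ at every point of $E(\F_q)$.

The zeros and poles of the function $h^N$ have orders divisible by $N$, and its fiber over $1$ is contained in $E(\F_q)$. Thus $X\Rightarrow T(N,N,m)$ by Lemma \ref{rules}\,(1).

The cover $w\mapsto1-w^m$ of $\PP^1$ has index $m$ over $1$ and $\infty$, and is \'etale elsewhere. By Lemma \ref{rules}\,(2), $X$ lies over the $w$-line with weight $N$ at the points of $\mu_m$ and weight $n$ at $\infty$. These are at least three points, so $X\Rightarrow T(n,n,n)$.

Now let $Y$ be any curve, and let $\beta$ be as in Lemma \ref{Belyi}. Take for $n$ the least common multiple of the ramification indices of $\beta$. Then Lemma \ref{rules}\,(2) gives $X\Rightarrow Y$.
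\end{proof}

\begin{cor}\label{line criterion}
The curve $X$ is universal in each of the following cases:
\begin{enumerate}[label={\rm(\alph*)}]
\item $p\neq2$, and $X$ lies over $\PP^1$ with five points of weight $2$;
\item $p\neq3$, and $X$ lies over $\PP^1$ with four points of weight $3$.
\end{enumerate}
\end{cor}

\begin{proof}
Put $m=2$ in case (a) and $m=3$ in case (b). There is a cyclic cover $E\to\PP^1$ of degree $m$ branched exactly at all but one of the given points, and $E$ has genus $1$. If $O\in E(k)$ lies over the remaining point, then $X\Rightarrow(E;mO)$ by Lemma \ref{rules}.
\end{proof}

\section{Line bundles and the partial Frobenius}

\begin{setting}\label{setting}
In this section and the next, $C$ is a curve of genus $g\geq0$ and $P,Q,R$ are three distinct points of $C$. We fix a model $C_0$ of $C$ over a finite field $\F_q\subset k$ over which $P,Q,R$ are rational. For an $\F_q$-scheme $B$, let $\Fr_B$ be its absolute $q$-Frobenius, and let
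\[
\tau=\mathrm{id}_{C_0}\times\Fr_B\colon\ C_0\times_{\F_q}B\longrightarrow C_0\times_{\F_q}B
\]
be the partial Frobenius. A divisor on $C_0$ and its pullback to $C_0\times_{\F_q}B$ are denoted by the same letter. Such a divisor is invariant under $\tau^*$.
\end{setting}

For $B=\Spec(k)$, the map $\tau$ is an automorphism of the scheme $C$. The following lemma is Drinfeld's \cite{Dri77,Mum78}; we include its short proof.

\begin{lem}[Drinfeld's vanishing lemma]\label{vanishing}
Let $M$ be a line bundle of degree $g-1$ on $C$. If $\tau^*M\cong M(R-x)$ for a point $x\neq R$, then $H^0(C,M)=H^1(C,M)=0$.
\end{lem}

\begin{proof}
For every integer $j$, pullback along $\tau$ gives a map
\[
H^0(C,M(jR))\longrightarrow H^0(C,M((j+1)R-x))\subset H^0(C,M((j+1)R)).
\]
Since $\tau$ fixes $R$ and $x\neq R$, it takes a section that generates $M(jR)$ at $R$ to one that generates $M((j+1)R)$ at $R$.

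Let $n$ be the least integer with $h^0(M(nR))>0$. By minimality, a nonzero section of $M(nR)$ generates it at $R$. Hence for every $j\geq n$ some section generates $M(jR)$ at $R$, and so $h^0(M(jR))=h^0(M((j-1)R))+1$. It follows that $h^0(M(jR))=j-n+1$ for $j\geq n$. For large $j$, Riemann--Roch gives $h^0(M(jR))=j$. Therefore $n=1$ and $h^0(M)=0$. Finally $h^1(M)=0$, because $\chi(M)=0$.
\end{proof}

Such line bundles exist in a family as $x$ runs over an \'etale cover of $C$.

\begin{lem}\label{Lang cover}
There are an \'etale cover $\pi\colon C'\to C$, a line bundle $\sN$ on $C'$, and a line bundle $\sL$ on
\[
S=C_0\times_{\F_q}C'=C\times_kC'
\]
of degree $g$ on the fibers of $\pr\colon S\to C'$, such that
\begin{equation}\label{shtuka}
\tau^*\sL\cong\sL(R-\Gamma)\otimes\pr^*\sN.
\end{equation}
Here $\Gamma\subset S$ is the graph of $\pi$.
\end{lem}

\begin{proof}
As $C_0$ has a rational point, its Picard scheme $\mathbf{Pic}$ represents the functor
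\[
B\longmapsto\Pic(C_0\times_{\F_q}B)/\Pic(B).
\]
Let $\Phi$ be the $q$-Frobenius of $\mathbf{Pic}$. If $\lambda\colon B\to\mathbf{Pic}$ classifies a line bundle $\sL$, then $\tau^*\sL$ is classified by $\lambda\circ\Fr_B=\Phi\circ\lambda$.

Translation by the rational class $gR$ identifies the map $\Phi-\mathrm{id}\colon\mathbf{Pic}^g\to\mathbf{Pic}^0$ with the Lang isogeny of $\mathbf{Pic}^0$. It is therefore finite, \'etale and surjective. Pull it back along
\[
C\longrightarrow\mathbf{Pic}^0,\qquad x\longmapsto\sO(R-x),
\]
and let $C'$ be a connected component of the result. Let $\sL$ be a line bundle classified by the projection $C'\to\mathbf{Pic}^g$. Then $\tau^*\sL$ and $\sL(R-\Gamma)$ have the same classifying map, which gives \eqref{shtuka}.
\end{proof}

\section{The unit equation on an \'etale cover}

\begin{thm}\label{unit equation}
In Setting \ref{setting}, there are an \'etale cover $\pi\colon C'\to C$ and a cover $u\colon C'\to\PP^1$ such that
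\begin{enumerate}[label={\rm(\arabic*)}]
\item $\dv(u)=\pi^*P-\pi^*Q+(q-1)D$, where the divisor $D$ is supported on $\pi^{-1}(R)$;
\item $u^{-1}(1)\subset\pi^{-1}(R)$.
\end{enumerate}
In particular, both $u$ and $1-u$ are units outside $\pi^{-1}\{P,Q,R\}$.
\end{thm}

\begin{proof}
Take $\pi$, $\sL$ and $\sN$ from Lemma \ref{Lang cover}, and put $W=C'\setminus\pi^{-1}(R)$. For a point $t$ of $C'$, a subscript $t$ denotes restriction to the fiber $\pr^{-1}(t)=C$. For $A\in C_0(\F_q)$, a subscript $A$ denotes restriction to $\{A\}\times C'=C'$.

\textbf{Step 1, a section of $\sL$.}
Let $t\in W(k)$. The absolute Frobenius commutes with $t\colon\Spec(k)\to C'$, so \eqref{shtuka} restricts to $\tau^*\sL_t\cong\sL_t(R-\pi(t))$. This relation is preserved when $\sL_t$ is twisted by a divisor on $C_0$. Lemma \ref{vanishing} thus gives
\begin{equation}\label{all twists}
H^0(C,\sL_t(Z))=H^1(C,\sL_t(Z))=0
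\quad\text{for every divisor $Z$ of degree $-1$ on $C_0$.}
\end{equation}
Taking $Z=-R$, we get $h^1(\sL_t)=0$ and $h^0(\sL_t)=1$. Hence the torsion-free sheaf $\pr_*\sL$ is a line bundle on $C'$, and over $W$ its formation commutes with base change. We tensor $\sL$ with the pullback of the inverse of this line bundle, which only changes $\sN$ in \eqref{shtuka}. There is then a section $s\in H^0(S,\sL)$ such that $s_t$ spans $H^0(C,\sL_t)$ for all $t\in W(k)$.

Applying \eqref{all twists} with $Z=-A$, we find
\begin{equation}\label{nonzero values}
s_t(A)\neq0\qquad\text{for all }t\in W(k)\text{ and }A\in C_0(\F_q).
\end{equation}
So $s_A$ is a nonzero section of $\sL_A$, and its divisor $D_A$ is supported on $\pi^{-1}(R)$.

\textbf{Step 2, the function $u$ and its divisor.}
Let $s'$ be the image of $\tau^*s$ under
\[
\tau^*\sL\cong\sL(R-\Gamma)\otimes\pr^*\sN\subset\sL(R)\otimes\pr^*\sN.
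\]
Let $A\in\{P,Q\}$. The curve $\{A\}\times C'$ is disjoint from $\{R\}\times C'$, and $\Gamma$ cuts out the divisor $\pi^*A$ on it. The map $\tau$ restricts to $\Fr_{C'}$ on this curve, so $(\tau^*s)_A$ is the section $s_A^{\otimes q}$ of $\sL_A^{\otimes q}$. Consequently $s'_A$ is a section of $\sL_A\otimes\sN$ with divisor $qD_A+\pi^*A$, and
\[
f_A=s'_A/s_A
\]
is a rational section of $\sN$ with divisor $(q-1)D_A+\pi^*A$. Define
\[
u=f_P/f_Q\in k(C')^\times.
\]
Then (1) holds with $D=D_P-D_Q$. In particular $u$ has a simple zero at each point over $P$, so it is nonconstant.

\textbf{Step 3, the fiber over $1$.}
Suppose that $u(t)=1$ for some $t\in W(k)$. Choose a basis of the fiber of $\sN$ at $t$, and regard $s_t$ and $s'_t$ as sections of $\sL_t(R)$. By \eqref{nonzero values}, $f_P$ and $f_Q$ are regular at $t$. Since $u(t)=1$, they take the same value $c\in k$ there. Hence $s'_t-cs_t$ vanishes at $P$ and at $Q$. By \eqref{all twists} with $Z=R-P-Q$, we obtain
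\[
s'_t=cs_t.
\]
As a section of $\sL_t(R)$, the right side vanishes at $R$. On the other hand, $\tau^*s_t$ does not vanish at $R$ by \eqref{nonzero values}. The inclusion $\sL_t(R-\pi(t))\subset\sL_t(R)$ is an isomorphism near $R$, so $s'_t$ does not vanish at $R$ either. This contradiction proves (2).
\end{proof}

\begin{rmk}
If $C$ has positive genus, we may first pass to an \'etale cover and choose $P,Q,R$ over a single point $x\in C(k)$. Then $u$ and $1-u$ are nonconstant units on a finite \'etale cover of $C\setminus\{x\}$. The analogous statement over $\mathbb C$ is false: every complex curve $C$ of genus at least $2$ has a point $x$ such that no connected finite \'etale cover of $C\setminus\{x\}$ carries a nonconstant unit \cite[Thm.~1.3]{LP23}.
\end{rmk}

The consequence that we need is that the genus of the target can be lowered to zero without changing three given weights.

\begin{cor}\label{genus reduction}
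Let $a,b,c$ be prime to $p$. If $X\Rightarrow(C;aP,bQ,cR)$, then $X\Rightarrow T(a,b,c)$.
\end{cor}

\begin{proof}
Enlarge $\F_q$ so that $a$ and $b$ divide $q-1$, and take $\pi$ and $u$ from Theorem \ref{unit equation}. Since $\pi$ is \'etale, Lemma \ref{rules}\,(2) shows that $X$ lies over $C'$ with weights $a,b,c$ at all points over $P,Q,R$ respectively. A zero of $u$ either lies over $P$ or has order divisible by $q-1$. A pole of $u$ either lies over $Q$ or has order divisible by $q-1$. Every point of $u^{-1}(1)$ lies over $R$. Thus Lemma \ref{rules}\,(1) applies to $u$.
\end{proof}

\section{Quotients of positive genus}

Corollary \ref{genus reduction} requires three weighted points. On a curve of positive genus one point is enough, because it has many preimages in an \'etale cover. The next lemma lets us assume that a quotient by a tame group has positive genus.

\begin{lem}\label{lifting}
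Let $X$ be a curve of genus $g\geq2$, and let $G\subset\Aut(X)$ have order prime to $p$. There are an \'etale cover $X'\to X$ and a lift of the action of $G$ to $X'$ such that
\begin{enumerate}[label={\rm(\arabic*)}]
\item every element of $G$ with a fixed point on $X$ has a fixed point on $X'$;
\item the curve $X'/G$ has genus at least $2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\ell$ be a prime not dividing $p|G|$, and let $X'\to X$ be the Galois \'etale cover with group $A=\pi_1(X)^{\mathrm{ab}}/\ell\cong(\Z/\ell)^{2g}$. Every automorphism of $X$ lifts to $X'$, and the lifts of the elements of $G$ form an extension of $G$ by $A$. This extension splits, since $|A|$ and $|G|$ are coprime. A splitting lifts the action of $G$ to $X'$.

Suppose that $\gamma\in G$ fixes $x\in X(k)$. The fiber of $X'$ over $x$ is a $\langle\gamma\rangle$-equivariant $A$-torsor. As $H^1(\langle\gamma\rangle,A)=0$, it contains a fixed point, and its fixed points form a torsor under $A^\gamma$. This proves (1), and shows that
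\[
|\Fix_{X'}(\gamma)|=|A^\gamma|\cdot|\Fix_X(\gamma)|\qquad(\gamma\neq1).
\]
The order of $\gamma$ is prime to $\ell$, so for $\gamma\neq1$ we have
\[
\dim_{\F_\ell}A^\gamma=\dim_{\F_\ell}H^1(X,\Z/\ell)^\gamma=2g(X/\langle\gamma\rangle)\leq2g-2.
\]
The Riemann--Hurwitz formula for the tame cover $X'\to X'/G$ now yields
\begin{align*}
|G|\bigl(2g(X'/G)-2\bigr)
&=\ell^{2g}(2g-2)-\sum_{\gamma\neq1}|\Fix_{X'}(\gamma)|\\
&\geq\ell^{2g-2}\Bigl(\ell^2(2g-2)-\sum_{\gamma\neq1}|\Fix_X(\gamma)|\Bigr).
\end{align*}
For large $\ell$ this is positive, which gives (2).
\end{proof}

\begin{cor}\label{three elements}
Let $X$ and $G$ be as in Lemma \ref{lifting}. Let $\gamma_1,\gamma_2,\gamma_3\in G$ be elements, not necessarily distinct, of orders $a,b,c$. If each of them has a fixed point on $X$, then $X\Rightarrow T(a,b,c)$.
\end{cor}

\begin{proof}
Take $X'$ from Lemma \ref{lifting}, and put $Y=X'/G$. For $y\in Y(k)$, let $m(y)$ be the order of the stabilizer of a point of $X'$ over $y$. Then $X\Rightarrow(Y,m)$, and there are points $y_1,y_2,y_3$ whose weights are divisible by $a,b,c$ respectively. Choose an \'etale cover $C\to Y$ of degree at least $3$, and distinct points $P,Q,R$ of $C$ over $y_1,y_2,y_3$. Lemma \ref{rules} gives $X\Rightarrow(C;aP,bQ,cR)$, and we conclude by Corollary \ref{genus reduction}.
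\end{proof}

\section{Universal curves}\label{sec:main}

It remains to pass from three points of equal weight on the line to the criterion of Corollary \ref{line criterion}.

\begin{prop}\label{triangle}
Let $e\geq4$ be prime to $p$. If $X\Rightarrow T(e,e,e)$, then $X$ is universal.
\end{prop}

\begin{proof}
\textbf{Case 1, $p$ is odd.}
Consider the double cover
\[
z\longmapsto v=\Bigl(\frac{z-1}{z+1}\Bigr)^2
\]
of the line. Its fiber over $0$ is the double point $z=1$, its fiber over $\infty$ is the double point $z=-1$, and its fiber over $1$ is $\{0,\infty\}$. By Lemma \ref{rules}\,(1), we have $X\Rightarrow T(2e,2,e)$.

Next apply Lemma \ref{rules}\,(2) to the cover of the $v$-line given by $w^e=v/(v-1)$. It has index $e$ over $v=0$ and $v=1$, and is \'etale elsewhere. We find that $X$ lies over the $w$-line with weight $2$ at $w=0$ and at each point of $\mu_e$. These are $e+1\geq5$ points, so Corollary \ref{line criterion}\,(a) applies.

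\textbf{Case 2, $p=2$.}
We claim that $X\Rightarrow T(e,e,3)$. This is clear if $3\mid e$, so assume that $3\nmid e$. Let $F$ be the Fermat curve $x^e+y^e+z^e=0$, which has genus at least $2$. The function $-(x/z)^e$ on $F$ has index $e$ at all points over $0,1,\infty$, and is \'etale elsewhere. Hence $X\Rightarrow F$ by Lemma \ref{rules}\,(2).

Let $\zeta$ and $\omega$ be roots of unity of orders $e$ and $3$. The automorphisms
\[
\alpha(x:y:z)=(\zeta x:y:z),\qquad\rho(x:y:z)=(y:z:x)
\]
of $F$ have orders $e$ and $3$. They lie in the subgroup $(\mu_e^3/\mu_e)\rtimes\Z/3$ of $\Aut(F)$, whose order $3e^2$ is odd. The automorphism $\alpha$ fixes the points with $x=0$. The automorphism $\rho$ fixes $(1:\omega:\omega^2)$, which lies on $F$ because $3\nmid e$. Corollary \ref{three elements}, applied to $\alpha,\alpha,\rho$, gives $F\Rightarrow T(e,e,3)$. The claim now follows from Lemma \ref{rules}\,(3).

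Finally, apply Lemma \ref{rules}\,(2) to $w\mapsto w^e$. It shows that $X$ lies over the line with weight $3$ at the $e\geq4$ points of $\mu_e$, so Corollary \ref{line criterion}\,(b) applies.
\end{proof}

\begin{rmk}\label{limits}
For a tame automorphism of order $e=2$ or $e=3$ with a fixed point, Corollary \ref{three elements} still gives $X\Rightarrow T(e,e,e)$. This alone does not imply universality, since the Fermat conic lies over $T(2,2,2)$ and the Fermat cubic lies over $T(3,3,3)$. For this reason our argument does not reach these two orders, and does not remove the branch point in Theorem \ref{main}\,(2).
\end{rmk}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Let $X$ be the curve and $\gamma$ the automorphism. Corollary \ref{three elements}, with $G=\langle\gamma\rangle$ and $\gamma_1=\gamma_2=\gamma_3=\gamma$, gives $X\Rightarrow T(e,e,e)$. So $X$ is universal by Proposition \ref{triangle}.

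(2) Choose an \'etale cover $C_1\to C$ with two distinct points $P_1,P_2$ over $P$. The group $\Pic^0(C_1)$ is divisible, so there is a function $h$ on $C_1$ with
\[
\dv(h)\equiv P_1-P_2\pmod e.
\]
Adjoining an $e$-th root of $h$ gives a cyclic cover $X\to C_1$ of degree $e$, totally ramified over $P_1$ and $P_2$ and \'etale elsewhere. The curve $X$ has genus at least $2$, and a generator of the Galois group has a fixed point. By (1), some \'etale cover $C'$ of $X$ dominates $Y$. The composite $C'\to X\to C_1\to C$ is \'etale outside $P$, and its ramification indices are $1$ or $e$.

(3) Write $U=C\setminus\Sigma$ and $V=Y\setminus\Sigma'$, with $C$ and $Y$ projective. If $g(C)=0$, then $|\Sigma|\geq3$. If $g(C)>0$, we can arrange that $|\Sigma|\geq3$ by replacing $C$ with an \'etale cover. Choose distinct $P,Q,R\in\Sigma$, and take $\pi$ and $u$ from Theorem \ref{unit equation}. Then $u$ restricts to a nonconstant morphism
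\[
\pi^{-1}(U)\longrightarrow\PP^1\setminus\{0,1,\infty\}.
\]
Let $\beta\colon Y\to\PP^1$ be the cover given by Lemma \ref{Belyi} for $(Y,\Sigma')$, and let $U'$ be a connected component of $\pi^{-1}(U)\times_{\PP^1}Y$. It is finite \'etale over $U$, and it maps nonconstantly to $\beta^{-1}(\PP^1\setminus\{0,1,\infty\})\subset V$. Since $\beta$ is tame and $\pi$ is \'etale everywhere, each completed local field at the boundary of $U'$ is obtained from one of $C$ by extracting a root of order prime to $p$. Hence $U'\to U$ is tame along the boundary.
\end{proof}

\begin{thebibliography}{Mum78}

\bibitem[And94]{And94}
G.~W.~Anderson, \emph{Rank one elliptic $A$-modules and $A$-harmonic series}, Duke Math. J. \textbf{73} (1994), 491--542.

\bibitem[BT02]{BT02}
F.~Bogomolov and Y.~Tschinkel, \emph{Unramified correspondences}, in: Algebraic number theory and algebraic geometry, Contemp. Math. \textbf{300}, Amer. Math. Soc., 2002, 17--25. Numbering as in arXiv:math/0202223.

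\bibitem[Buo26]{Buo26}
F.~Buonerba, \emph{Belyi maps with bounded ramification and universal curves}, arXiv:2612.27302 (2026).

\bibitem[Dri77]{Dri77}
V.~G.~Drinfeld, \emph{Commutative subrings of certain noncommutative rings}, Funct. Anal. Appl. \textbf{11} (1977), 9--12.

\bibitem[Ful69]{Ful69}
W.~Fulton, \emph{Hurwitz schemes and irreducibility of moduli of algebraic curves}, Ann. of Math. (2) \textbf{90} (1969), 542--575.

\bibitem[LP23]{LP23}
A.~Landesman and B.~Poonen, \emph{Obstructions to applying the Baker--Bilu method for determining integral points on curves}, arXiv:2306.11799 (2023).

\bibitem[Mum78]{Mum78}
D.~Mumford, \emph{An algebro-geometric construction of commuting operators and of solutions to the Toda lattice equation, Korteweg de Vries equation and related non-linear equations}, in: Proceedings of the International Symposium on Algebraic Geometry (Kyoto, 1977), Kinokuniya, 1978, 115--153.

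\bibitem[Poo05]{Poo05}
B.~Poonen, \emph{Unramified covers of Galois covers of low genus curves}, Math. Res. Lett. \textbf{12} (2005), 475--481.

\bibitem[Sa\"i97]{Sai97}
M.~Sa\"idi, \emph{Rev\^etements mod\'er\'es et groupe fondamental de graphe de groupes}, Compositio Math. \textbf{107} (1997), 319--338.

\bibitem[SY20]{SY20}
Y.~Sugiyama and S.~Yasuda, \emph{Belyi's theorem in characteristic two}, Compos. Math. \textbf{156} (2020), 325--339.

\bibitem[Tam03]{Tam03}
A.~Tamagawa, \emph{Arithmetic geometry of coverings of curves in positive characteristic} (in Japanese), RIMS K\^oky\^uroku \textbf{1324} (2003), 1--6.

\bibitem[Tam21]{Tam21}
A.~Tamagawa, \emph{Correspondences on curves in positive characteristic}, in: Abelian varieties and number theory, Contemp. Math. \textbf{767}, Amer. Math. Soc., 2021.

\bibitem[Tha93]{Tha93}
D.~S.~Thakur, \emph{Shtukas and Jacobi sums}, Invent. Math. \textbf{111} (1993), 557--570.

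\end{thebibliography}

\end{document}
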